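\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\bs}{\backslash}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Rationality of homogeneous varieties]{Rationality of homogeneous varieties up to dimension 53}
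\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rationality of $G/H$, for connected linear algebraic groups $H\subseteq G$ over an algebraically closed field of characteristic zero. We prove that $G/H$ is rational if $\dim(G/H)\leqslant 53$; the bound of Chin and Zhang was $10$. In any dimension, we prove that $G/H$ is rational if $H$ has semisimple rank at most $2$, or if $G\to G/H$ has a rational section. The bound $2$ on the rank cannot be raised to $6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic zero. Connected linear algebraic groups $G$ over $k$ are rational by a theorem of Chevalley, so their homogeneous varieties $G/H$ are unirational. Saltman's examples show that $G/H$ can fail to be rational when $H$ is finite (cf.~\cite[Rem.~1.3]{CZ}). Our subject is the connected case.

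\begin{problem}
For which connected closed subgroups $H\subseteq G$ is the variety $G/H$ rational?
\end{problem}

Mukai and Umemura \cite[Lemma~1.15]{MU} proved rationality in dimension $\leqslant4$. The closest work to ours is that of Chin and Zhang. They proved it when $H$ is solvable \cite[Th.~2.9]{CZ}, when $\dim(G/H)\leqslant10$ \cite[Th.~5.9]{CZ}, and for subgroups of maximal rank in groups of certain types \cite[Th.~3.1]{CZ}. They left open the cases of $G_2/\PGL_2$ and $\SL_4/\SL_2$, of dimensions $11$ and $12$. Later, Popov \cite{Po} proved that all adjoint orbits of reductive groups are rational.

\begin{setup}
Our main results are theorems~\ref{ThSection}, \ref{ThRank} and~\ref{ThDim}. In all three, $G$ and $H$ are connected.

Theorem~\ref{ThDim} states that \emph{$G/H$ is rational whenever $\dim(G/H)\leqslant53$}. This includes the two open cases just mentioned.

Theorem~\ref{ThRank} states that \emph{$G/H$ is rational whenever $H$ has semisimple rank at most $2$}. The semisimple rank is the rank of the quotient by the radical, so solvable groups are the case of rank $0$. The two theorems together show that if $G$ has semisimple rank at most $5$, then $G/H$ is rational for every connected $H$ (cor.~\ref{rank5}).

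Theorem~\ref{ThSection} states that \emph{$G/H$ is rational whenever $G\to G/H$ has a rational section}, for example when $H$ is special in the sense of Serre. Stable rationality is obvious in this situation, and the point is to remove the extra variables.
\end{setup}

\begin{remark}
The proofs use Galois cohomology to construct a fibration over $G/H$ with rational fibres and rational total space. A maximal unipotent subgroup of $G$ splits off many independent variables from $G/H$, and we use these to absorb the fibres. This develops an idea of \cite[Lemma~2.11]{CZ}, combined with the familiar double fibration argument behind the no-name lemma.

We do not determine the optimal bounds. The number $53$ is where our case analysis stops. For the rank, prop.~\ref{six} shows that the optimal bound is at most $5$.
\end{remark}

\begin{setup}
Quotients of varieties are rational quotients, and $\sim$ denotes birational equivalence. The letter $K$ denotes any field containing $k$. As $-1$ is a square in $K$, we have $2=0$ in its Witt ring, and we write $\pf{t_1,\dots,t_s}=\bigotimes_l\langle1,t_l\rangle$.

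The group $G$ is always connected, $U$ is a maximal unipotent subgroup of $G$, and $X=G/H$. We write $o(X)$ for the dimension of a general $U$-orbit in $X$. An $H$-torsor over $K$ is \emph{admissible} if the induced $G$-torsor is trivial. The admissible torsors are exactly the fibres of $G\to X$ over $K$-points. If $E$ is the fibre over $x$ and $H'\subseteq H$, then the fibre of $G/H'\to X$ over $x$ is the twist ${}^E(H/H')$.
\end{setup}

\section{Quotients with a rational section}

This section gives several ways of passing from stable rationality to rationality. They all rest on the following result; see \cite[Th.~10]{Ro} and \cite[Lemmas~2.4, 2.6 and Rem.~2.8]{CZ}.

\begin{lemma}[Rosenlicht]\label{Ros}
Let a split connected solvable $K$-group $M$ act on a geometrically irreducible $K$-variety $Y$. Then $Y\dashrightarrow M\bs Y$ has a rational section, and $Y\sim(M\bs Y)\times\A^d$ over $K$, where $d$ is the dimension of a general orbit.
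\end{lemma}

We note two consequences. First, if $Z\subseteq G$ is finite and central, then $G/H\sim G/HZ$, since these varieties have the same dimension and the same quotient by a Borel subgroup. So we may change $G$ by a central isogeny. Second, if $\Gamma$ lies in a Borel subgroup $B$, then the big cell gives $U\bs G/\Gamma\sim B/R_u(G)\Gamma$. So $U\bs G/\Gamma$ is rational, of dimension at most $\dim(B/\Gamma)$.

\begin{setup}
A \emph{rational fibration} is a smooth morphism whose fibre over every $K$-point is $K$-rational, for every $K$. A composite of rational fibrations is again one. A subgroup $H'\subseteq H$ is a \emph{rational reduction} of $H$ (in $G$) if $G/H'\to G/H$ is a rational fibration. Equivalently, ${}^E(H/H')$ is rational for every admissible $E$.
\end{setup}

\begin{lemma}\label{cancel}
Let $Z\to X$ be a $G$-equivariant rational fibration of relative dimension $m\leqslant o(X)$. If $U\bs Z$ is rational, then so is $X$.
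\end{lemma}

\begin{proof}
Put $K=k(U\bs X)$. A rational section of $X\dashrightarrow U\bs X$ is a point $x\in X(K)$. The generic fibre of $U\bs Z\dashrightarrow U\bs X$ is $U_x\bs Z_x$. The stabilizer $U_x$ is unipotent, hence connected and split. Thus $\A^m_K\sim Z_x\sim(U_x\bs Z_x)\times\A^s$ for some $s$, which means that
\[
(U\bs X)\times\A^m\ \sim\ (U\bs Z)\times\A^s .
\]
The right side is rational, and $X\sim(U\bs X)\times\A^{o(X)}$.
\end{proof}

The same proof works for a split group over any field of characteristic zero.

\begin{lemma}\label{abelian}
Let $\Gamma$ be a finite abelian rational reduction of $H$, generated by $m$ elements. Then $X$ is rational in each of the following cases.
\begin{itemize}
\item[(a)] Every $\Gamma$-torsor is admissible, and $\dim H\leqslant o(X)$.
\item[(b)] There are characters $\chi_1,\dots,\chi_s:\Gamma\to\mu_2$, with $s\geqslant2$, such that a $\Gamma$-torsor $E$ is admissible exactly when $\pf{\chi_1(E),\dots,\chi_s(E)}$ is hyperbolic, and
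\[
\dim H+m+2^{s-1}-1\leqslant o(X).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The generic torsor of a faithful $\Gamma$-module $V$ is admissible, so there is an equivariant rational map $V\dashrightarrow G/B$. As $\Gamma$ is abelian and fixes a smooth point of $V$, it fixes a point of the complete variety $G/B$ \cite[Prop.~A.2]{RY}. Thus $\Gamma$ lies in a Borel subgroup, and lemma~\ref{cancel} applies to $Z=G/\Gamma$.

(b) If the $\chi_l$ are dependent, the Pfister form is always hyperbolic and (a) applies. Otherwise, embed $\Gamma$ in a torus $T$ of dimension $m$, and extend the $\chi_l$ to $T$. Their squares $t_l$ are characters of $T/\Gamma$, independent modulo $2$. We can choose the extensions so that the $t_l$ are part of a basis of the character lattice of $T/\Gamma$. Let
\[
W=\{(y,v)\in T\times\A^{2^{s-1}} : t_s(y)=\pf{t_1(y),\dots,t_{s-1}(y)}(v)\},
\]
with $\Gamma$ acting on $y$, and let $Z=(G\times W)/\Gamma$.

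The twist of $W$ by an admissible torsor is a family of smooth affine quadrics over a trivial $T$-torsor, and its generic member has a rational point. Hence $Z\to G/\Gamma\to X$ is a rational fibration, of relative dimension $\dim H+m+2^{s-1}-1$.

On the other hand, $W/\Gamma$ is rational, since its equation can be solved for $t_s$. The generic fibre of $W\to W/\Gamma$ is an admissible torsor, so $U\bs Z\sim(U\bs G)\times(W/\Gamma)$ is rational. Now apply lemma~\ref{cancel}.
\end{proof}

\begin{theorem}\label{ThSection}
Let $H\subseteq G$ be connected linear algebraic groups. If $G\to G/H$ has a rational section, in particular if $H$ is special, then $G/H$ is rational.
\end{theorem}

\begin{proof}
By translating the section we see that every admissible torsor is trivial. Choose Borel subgroups $B_H\subseteq B$ of $H$ and $G$, and put $Z=G/B_H$. Then $U\bs Z$ is rational, of dimension at most $\dim(B/B_H)\leqslant\dim X$.

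Take $K$ and $x$ as in the proof of lemma~\ref{cancel}. The stabilizer of $x$ in $G_K$ is isomorphic to $H_K$, and $Z_x$ is its flag variety. The split unipotent group $U_x$ fixes a $K$-point of $Z_x$ \cite[15.2]{Bo}. It therefore lies in the unipotent radical $U'$ of a Borel $K$-subgroup. Since $U'$ has an open orbit with a $K$-point in $Z_x$, we get $U_x\bs Z_x\sim U_xR_u(H_K)\bs U'$, which is rational.

Thus $U\bs Z\sim(U\bs X)\times\A^m$ for some $m$. The inequality $\dim(U\bs Z)\leqslant\dim X$ gives $m\leqslant o(X)$, so $X$ is rational.
\end{proof}

We end the section with a standard reduction. Call $(G,H)$ \emph{reduced} if $G$ is semisimple and simply connected, $H$ is connected and semisimple, $H$ lies in no proper parabolic subgroup, and $H$ maps onto no simple factor of $G$.

\begin{lemma}\label{reduced}
If there is a non-rational $G/H$ with $H$ connected, then one of least dimension comes from a reduced pair. The same holds among the pairs in which $H$ has semisimple rank $\leqslant2$.
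\end{lemma}

\begin{proof}
Minimize first $\dim X$ and then $\dim G$. By \cite[Lemma~2.10]{CZ}, $G$ is semisimple, and we may take it simply connected. If $H$ lay in a proper parabolic subgroup $P$, then $X\sim G/P\times P/H$ would be rational. Hence $H$ is semisimple \cite[Lemma~3.5]{CZ}. Finally, suppose that $G=G_1\times G'$ and $H$ maps onto the simple factor $G_1$. Then $X=G'/(H\cap G')$, and $H\cap G'$ is connected because $G_1$ is simply connected. This contradicts minimality. None of these steps increases the semisimple rank of the stabilizer.
\end{proof}

\section{Quotients by subgroups of semisimple rank two}

In this section $G$ is semisimple and simply connected, with simple factors $G_i$. The aim is theorem~\ref{ThRank}; the lemmas leading to it are also used in section~\ref{ctd}.

\begin{setup}\label{Rost}
A simply connected absolutely simple $K$-group has a Rost invariant $R$, which assigns to each torsor a class in $H^3(K,\mathbb{Q}/\mathbb{Z}(2))$ \cite{GMS}. We write $R_i(E)$ for the invariant of the $G_i$-torsor induced by $E$. We use three facts.
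\begin{itemize}
\item[(R1)] Only the trivial torsor has $R=0$, if the group is split of type $A$, $C$, $G_2$, $F_4$, $E_6$ or $E_7$, or is the split $\Spin_n$ with $n\leqslant14$ \cite{Ga}. For every $n$, a $\Spin_n$-torsor is trivial exactly when its quadratic form is split, and $R$ is the Arason invariant.
\item[(R2)] If $A$ is central simple of prime degree, then $H^1(K,\SL_1(A))=K^*/\mathrm{Nrd}(A^*)$, and $R$ is injective on this group \cite{MS}. In degree $2$ it is given by $\lambda\mapsto(\lambda)\cup[A]$.
\item[(R3)] Let $N=\prod N_j$ be a product of simply connected simple groups, and let $H'$ act on each $N_j$ by inner automorphisms. The torsors under $N\rtimes H'$ lying over an $H'$-torsor $E'$ have the form $\eta\cdot E'$, with $\eta=(\eta_j)\in H^1(K,{}^{E'}N)$. For a homomorphism $N\rtimes H'\to G_i$ which has Dynkin index $d_{ij}$ on $N_j$,
\[
R_i(\eta\cdot E')=R_i(E')+\textstyle\sum_jd_{ij}R(\eta_j).
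\]
This combines the functoriality of $R$ with the twisting formula \cite[Lemme~7]{Gi}.
\end{itemize}
\end{setup}

\begin{lemma}\label{standard}
The groups $H=\SO_n$, $G_2$, $\Spin_7$, $\PGL_3$ contain subgroups $\Gamma\cong\mu_2^{n-1}$, $\mu_2^3$, $\mu_2^4$, $\mu_3^2$ respectively, such that every twist of $H/\Gamma$ is rational. Torsors under $\SO_3$ or $\PGL_3$ become trivial under any homomorphism to $G$.
\end{lemma}

We call these subgroups, and their products, \emph{standard}.

\begin{proof}
For $\SO_n$, take the diagonal subgroup. A twist of $H/\Gamma$ parametrizes the ordered orthogonal frames of lines in a quadratic space, so it is open in a tower of projective bundles. The same holds for $G_2$, where one takes triples of anisotropic lines of pure octonions with $\ell_2\perp\ell_1$ and $\ell_3\perp\ell_1,\ell_2,\ell_1\ell_2$. Twists of $\Spin_7/(G_2\times\mu_2)$ are open in $\bP^7$, which reduces $\Spin_7$ to $G_2$.

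For $\PGL_3$, take the pairs of lines spanned by units $x,y$ of an algebra of degree $3$ with $yx=\zeta xy$, where $\zeta$ is a primitive cube root of unity. The first line runs over an open part of the quadric $\mathrm{Trd}(x)=\mathrm{Trd}(x^2)=0$. This quadric has a point of odd degree, hence a rational point by Springer's theorem. The second line runs over an open part of a projective plane.

For the last assertion, $\Gamma$ has two generators, and two commuting semisimple elements of $G$ lie in a torus \cite{St}.
\end{proof}

\begin{lemma}\label{semidirect}
Let $H=N\rtimes H'\subseteq G$ be as in \textup{(R3)}, with all $N_j\cong\SL_p$, where $p=2$ or $3$. Suppose that $R_i$ vanishes on all $H'$-torsors for each $i$ in a set $I$. Suppose also that the columns of $(d_{ij})_{i\in I}$ are independent modulo $p$. Then $H'$ is a rational reduction of $H$.
\end{lemma}

\begin{proof}
If $\eta\cdot E'$ is admissible, then $\sum_jd_{ij}R(\eta_j)=0$ for $i\in I$. The classes $R(\eta_j)$ are killed by $p$, so they all vanish, and $\eta$ is trivial by (R2). The twist of $H/H'$ is therefore ${}^{E'}N$. Its factors are rational, as is every reductive group of rank $\leqslant2$ \cite{Vo}.
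\end{proof}

\begin{lemma}\label{dichotomy}
Let $H$ be one of $\SO_4$, $G_2$, $\SO_3\times\SO_3$, $\SO_5$, with standard subgroup $\Gamma=\mu_2^m$, so that $m=3$ or $4$. Let $H\to G_i$ be a homomorphism. Then one of the following holds.
\begin{itemize}
\item[(a)] Every $\Gamma$-torsor becomes trivial in $G_i$.
\item[(b)] The $\Gamma$-torsor $(t_1,\dots,t_m)$ becomes trivial in $G_i$ exactly when $\pf{t_1,\dots,t_m}$ is hyperbolic. Moreover, if $m=4$, then $G_i=\Spin_n$ with $n\geqslant15$.
\end{itemize}
\end{lemma}

\begin{proof}
The value of $R_i$ on the generic $\Gamma$-torsor is unramified on the torus with coordinates $t_l$, vanishes at the identity, and depends only on the square classes of the $t_l$. It is therefore a sum of symbols $(t_a)\cup(t_b)\cup(t_c)$ modulo $2$. We regard it as an element $\rho\in\Lambda^3\Gamma^\vee$. By specialization, $\rho$ computes $R_i$ on all $\Gamma$-torsors. If $m=4$, the normalizer of $\Gamma$ in $H$ has no non-zero fixed vector in $\Lambda^3\Gamma^\vee\cong\Gamma$, so $\rho=0$.

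Suppose $\rho\neq0$, so that $m=3$. If a torsor becomes trivial, its symbol vanishes, and $\pf{t_1,t_2,t_3}$ is hyperbolic. Conversely, if this form is hyperbolic, then $\langle t_1,t_2,t_3,t_1t_2t_3\rangle$ represents $1$. We have $\Gamma\subseteq\SO_4\subseteq H$, and the induced $\SO_4$-torsor then comes from $\SO_3$. It becomes trivial by lemma~\ref{standard}. So (b) holds.

Now suppose $\rho=0$. By (R1), only $\Spin_n$ and $E_8$ need attention. For $\Spin_n$, decompose the natural module into characters of $\Gamma$. After adding $\langle1\rangle$ if $n$ is odd, the Witt class of the twisted form is a sum of forms $\pf{t_l:l\in J}$, over a fixed family of non-empty sets $J$. Its discriminant, Clifford invariant and Arason invariant vanish for generic $t$. Hence only $|J|=4$ can occur, and this requires $n\geqslant15$.

For $E_8$, replace $\Gamma$ by its image. An involution in $E_8$ either has centralizer $(E_7\times\SL_2)/\mu_2$, or has trace $-8$ on the Lie algebra. Suppose $\gamma\in\Gamma$ is of the first kind. Through the centralizer of $\gamma$, a $\Gamma$-torsor $E$ defines a quaternion algebra $Q$. Multiply $E$ by the $\langle\gamma\rangle$-torsor given by an indeterminate $\lambda$. Then (R3) gives $(\lambda)\cup[Q]=0$, so $Q$ is split. The torsor induced by $E$ therefore lifts to $E_7\times\SL_2$. Since $E_7$ has Dynkin index $1$, the lift is trivial by (R1).

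If all involutions of $\Gamma$ have trace $-8$, then a subgroup of order $2^l$ has a centralizer of dimension $2^{8-l}-8$. These dimensions are $120,56,24,8$. An involution of a semisimple Lie algebra is a Chevalley involution if its fixed space has dimension equal to the number of positive roots. Along a flag in $\Gamma$, the connected centralizers are therefore $D_8$, $D_4^2$, $A_1^8$ and a maximal torus. All of these have rank $8$. So $\Gamma$ centralizes a maximal torus, hence lies in it, and (a) holds.
\end{proof}

\begin{theorem}\label{ThRank}
Let $H\subseteq G$ be any connected linear algebraic groups. If $H$ has semisimple rank at most $2$, then $G/H$ is rational.
\end{theorem}

\begin{proof}
By lemma~\ref{reduced} we may take the pair to be reduced. The case $\dim X\leqslant53$ is contained in theorem~\ref{ThDim}, whose proof does not use the present theorem. So let $\dim X\geqslant54$. By theorem~\ref{ThSection} we may assume that $H$ is not special.

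In a reduced pair, $G$ has no factor $\SL_2$. Hence $\dim U\geqslant\frac38\dim G\geqslant\frac38(54+\dim H)$. Let $u_H$ be the number of positive roots of $H$. Then $o(X)\geqslant\dim U-u_H$, and this integer is at least $20$ for each of the types $A_1$, $A_1^2$, $A_2$, $B_2$, $G_2$.

If $H$ is $\SO_3$, $\SL_2\times\SO_3$ or $\PGL_3$, apply lemma~\ref{abelian}(a) to the standard subgroup of $\SO_3$ or $\PGL_3$. The remaining groups are those of lemma~\ref{dichotomy}. If its first alternative holds for every $G_i$, then lemma~\ref{abelian}(a) applies again. Otherwise we use lemma~\ref{abelian}(b). For $m=3$ it suffices that $o(X)\geqslant14+3+3$, which holds. For $m=4$ it suffices that $o(X)\geqslant10+4+7$. In this case $G$ has a factor $\Spin_n$ with $n\geqslant15$, so $o(X)\geqslant49-4$.
\end{proof}

\section{Homogeneous varieties of low dimension}

This section describes a hypothetical smallest counter-example to theorem~\ref{ThDim}. The next one shows that it does not exist.

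\begin{setup}\label{min}
Suppose that $X=G/H$ is not rational, that $\dim X\leqslant53$, and that all homogeneous varieties of smaller dimension with connected stabilizer are rational. By lemma~\ref{reduced}, we take $(G,H)$ reduced. Let $H_i$ be the image of $H$ in the simple factor $G_i$, and put $\delta_i=\dim(G_i/H_i)$.

We call the simple normal subgroups $H^{(j)}$ of $H$ its \emph{components}. Let $\nu_j$ be the number of $G_i$ to which $H^{(j)}$ maps non-trivially, and call $H^{(j)}$ \emph{shared} if $\nu_j\geqslant2$. Then
\[
\dim X=\sum_i\delta_i+\sum_j(\nu_j-1)\dim H^{(j)}.\tag{$*$}\label{dim}
\]
The incidence graph of factors and components is connected, since otherwise $X$ would be a product of smaller homogeneous varieties. Also, $X$ is not spherical, by lemma~\ref{Ros}. Recall that symmetric varieties are spherical.

Suppose $G_i=\Spin_n$, a notation that we reserve for $n\geqslant7$. Then $H_i$ stabilizes no non-zero isotropic subspace. So the natural module is an orthogonal sum of pairwise non-isomorphic irreducible $H_i$-modules, which we call its \emph{blocks}. A block $V_0$ is \emph{full} if $H_i$ maps onto $\SO(V_0)$.
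\end{setup}

\begin{lemma}\label{exclude}
Under the assumptions of \ref{min}, the following hold.
\begin{itemize}
\item[(a)] $H_i$ lies in no connected $M\subsetneq G_i$ for which $G_i\to G_i/M$ has a rational section.
\item[(b)] If $G_i=\Spin_n$ has a full block of dimension at least $\max(5,n/2)$, then the component acting on it is shared.
\item[(c)] If exactly one component of $H_i$ is shared, and it has type $A_1$, then $H_i$ is not of type $A_1$ and $G_i/H_i$ is not spherical.
\end{itemize}
\end{lemma}

\begin{proof}
Write $G=G_i\times G'$. In each case we assume the contrary and show that $X$ is rational.

(a) We have $X\sim(G_i/M)\times\bigl((M\times G')/H\bigr)$. The first factor is rational by theorem~\ref{ThSection}, and the second by minimality.

(b) Write the natural module as $V=V_0\perp V_1$, where $V_0$ is the given block. The component acts trivially on $V_1$: the only other possibility is $\dim V_0=\dim V_1=8$, which gives $\delta_i\geqslant64$. Replace $G_i$ by $\SO(V)$. Then $H=\SO(V_0)\times H'$ with $H'\subseteq\SO(V_1)\times G'$. Thus $X=(Y\times G')/H'$, where $Y$ is the variety of isometric embeddings $V_1\to V$.

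Choose an isotropic subspace $L\subset V$ of dimension $\dim V_1$, with stabilizer $P$. The fibres of $Y\to\mathrm{Hom}(V_1,V/L^\perp)$ over isomorphisms are single $R_u(P)$-orbits. By lemma~\ref{Ros}, $X$ is birational to $(\GL(V_1)\times G')/H'$ times an affine space of positive dimension. Minimality applies.

(c) Let $H'$ be the image of $H$ in $G'$. By Goursat's lemma, $H=H_i\times_CH'$ with $C\cong\SL_2$ or $\SO_3$. The variety $G'/H'$ is rational by minimality. If $H_i$ has type $A_1$, then $H_i=C=\SO_3$ by (a). The fibres of $X\to G'/H'$ are then trivial $G_i$-torsors, by lemma~\ref{standard}.

Suppose instead that $G_i/H_i$ is spherical. Choose a Borel subgroup $B_i$ with $B_iH_i$ open in $G_i$. Let $S$ be the image of $B_i\cap H_i$ in $C$, and let $H''$ be the preimage of $S$ in $H'$. Then $B_i\bs X\sim G'/H''$, so it suffices to show that $G'/H''$ is rational. The group $S$ is an extension of a diagonalizable group by a unipotent one. Hence it is the standard subgroup of $\SO_3$, or it lies in a Borel subgroup $B_C$ of $C$. In the first case $G'/H''\to G'/H'$ is a rational fibration. In the second, let $P'\subset H'$ be the parabolic subgroup above $B_C$. Then $G'/H''\sim(G'/P')\times(B_C/S)$, and $\dim(G'/P')=\dim(G'/H')+1<\dim X$.
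\end{proof}

In the table below, an integer $a$ denotes a full block of dimension $a$. The block $5'$ is the $5$-dimensional module of $\SO_3$, and $\mathrm{ad}$ is the adjoint module of $\PGL_3$. The blocks $8'$ and $8''$ are the modules $2\otimes4$ of $A_1C_2$ and of $A_1^2$. One component of type $A_1$ may act on several blocks. Each such coincidence adds $3$ to the value of $\delta_i$ shown in brackets.

\begin{proposition}\label{table}
Under the assumptions of \ref{min}, each pair $(G_i,H_i)$ appears in the following table, up to automorphisms of $G_i$.
\begin{center}\upshape\small
\begin{tabular}{l|l}
$G_i$ & $H_i$ or its blocks, and $[\delta_i]$\\ \hline
$\SL_n$, $3\leqslant n\leqslant9$ & $\SO_n$ $[5,9,14,20,27,35,44]$\\
$\SL_5$; $\SL_7$ & $\SO_3$ [21];\quad $\SO_3$ [45], $G_2$ [34]\\
$\SL_8$ & $\Spin_7$ [42], $A_1A_3$ [45], $A_1C_2$ [50]\\
$\Sp_6$; $\Sp_8$ & $\SL_2\times\SO_3$ [15];\quad $A_1^3$ acting on $2\otimes2\otimes2$ [27]\\
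$\Sp_{10}$ & $\SL_2\times\SO_5$ [42], $\SL_2\times\SO_3$ [49]\\ \hline
$\Spin_8$; $\Spin_9$, one block & $\PGL_3$ [20];\quad $A_1^2$ [30], $A_1$ [33]\\
$\Spin_{10}$; $\Spin_{11}$; $\Spin_{12}$, one block & $B_2$ [35];\quad $A_1$ [52];\quad $A_1C_3$ [42]\\
$\Spin_n$, two blocks & $(3,4)$ [12], $(4,4)$ [16]\\
 & $(3,5')$ [22], $(4,5')$ [27], $(5',5')$ [39]\\
 & $(3,5)$ [15], $(4,5)$ [20], $(3,6)$ [18]\\
 & $(3,8')$ [39], $(4,8')$ [47], $(3,8'')$ [46]\\
 & $(3,\mathrm{ad})$ [44], $(4,\mathrm{ad})$ [52]\\
$\Spin_n$, three blocks & $(3,3,3)$ [27], $(3,3,4)$ [33], $(3,3,5')$ [46]\\
 & $(3,4,4)$ [40], $(4,4,4)$ [48]\\
 & $(3,3,5)$ [39], $(3,4,5)$ [47]\\ \hline
$G_2$ & $\SO_4$ [8], $\SO_3$ [11]\\
$F_4$ & $A_1C_3$ [28], $\SO_3\times G_2$ [35], $A_2^2$ [36]\\
 & $\SL_3\times\SO_3$ [41], $\PGL_3$ [44]\\
 & $A_1^r$ with $r\leqslant3$ $[52-3r]$
\end{tabular}
\end{center}
If $G$ is not simple, then $\delta_i\leqslant39$. Equality forces $G=G_i\times G_2$, with both components of $\SO_4\subset G_2$ shared.
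\end{proposition}

\begin{proof}
We list the proper semisimple subgroups of codimension $\leqslant53$ which lie in no proper parabolic subgroup, using Dynkin's classification \cite{Dy} and the dimensions of the small irreducible modules. We discard those excluded by lemma~\ref{exclude}.

Part (a) of that lemma applies to the following subgroups $M$.
\begin{itemize}
\item Special groups.
\item $\Spin_{n-1}\subset\Spin_n$, by Witt cancellation.
\item $G_2\subset\Spin_7$, $\Spin_9\subset F_4$ and $F_4\subset E_6$. These have Dynkin index $1$, so (R1) applies.
\item The connected preimages in $\Spin_n$ of $\SO_a\times G_2\subset\SO_{a+7}$ and $\SO_a\times\Spin_7\subset\SO_{a+8}$, for $a\leqslant6$.
\end{itemize}
In the last case, an admissible torsor twists the second block into a form with trivial Clifford invariant. The same then holds for the first block, which is therefore split. Hence the second block is split too. So the twist of $M$ is split, and the torsor is trivial.

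\emph{Types $A$ and $C$.} The natural module is irreducible under $H_i$, because products of symplectic groups are special. For the same reason it is not symplectic in type $A$. One has $\delta_i\geqslant54$ for $\SL_n$ with $n\geqslant10$ and for $\Sp_{2n}$ with $2n\geqslant12$. Below these ranks, the non-special subgroups with $\delta_i\leqslant53$ are those shown.

\emph{Types $B$ and $D$.} Every block has dimension $\geqslant3$. If the blocks have dimensions $a_l$, and the image of $H_i$ in $\SO_{a_l}$ has codimension $\kappa_l$, then
\[
\delta_i\geqslant\textstyle\sum_{l<l'}a_la_{l'}+\sum_l\kappa_l .
\]
So there are at most three blocks. The blocks with $0<\kappa\leqslant53$ are as follows, with $\kappa$ in brackets:
\begin{align*}
a=5&:\ 5'\,[7]; & a=7&:\ G_2\,[7],\ \SO_3\subset G_2\,[18];\\
a=9&:\ A_1^2\,[30],\ A_1\,[33]; & a=8&:\ \Spin_7\,[7],\ 8'\,[15],\ \mathrm{ad}\,[20],\ 8''\,[22];\\
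a=10&:\ B_2\,[35]; & a=11&:\ A_1\,[52];\qquad a=12:\ A_1C_3\,[42].
\end{align*}
In $\Spin_8$, triality turns the single blocks $\Spin_7$, $8'$, $8''$ into $(1,7)$, $(3,5)$, $(3,5')$. This gives the entries shown, together with further ones having a full block of dimension $b\geqslant\max(5,n/2)$. We remove those below.

\emph{Exceptional types.} The subgroups of $G_2$ not contained in $\SL_3$ are as shown. In $F_4$ we need only look inside the maximal subgroups $A_1C_3$, $A_1G_2$, $A_2^2$ and $A_1$. The subgroup $A_1^2C_2$ of the first lies in $\Spin_9$, and what remains is shown. In $E_6$ there remain the symmetric subgroups $A_1A_5$ and $C_4$, with $\delta_i=40$ and $42$. In $E_7$ and $E_8$ one has $\delta_i\geqslant64$.

\emph{Large full blocks.} In all the pairs found, a component of rank $\geqslant2$ forces $\delta\geqslant14$, and one of rank $\geqslant3$ forces $\delta\geqslant18$. By lemma~\ref{exclude}(b) and \eqref{dim}, a full block of dimension $b\geqslant\max(5,n/2)$ therefore requires $b=5$ and $\delta_i\leqslant29$, or $b=6$ and $\delta_i\leqslant20$. In the case $(5,5)$ both components would be shared, giving $\dim X\geqslant25+14+20$. This leaves $(3,5)$, $(4,5)$ and $(3,6)$.

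\emph{The last assertion.} Suppose that $G$ is not simple. By lemma~\ref{exclude}(c), no $H_l$ has type $A_1$. So every $\delta_l\geqslant8$, and the pairs with $\delta_l<15$ are symmetric. If $G$ has three or more factors, then $\delta_i\leqslant37$. Suppose it has just two, $G_i$ and $G_l$. If they share only one $A_1$, then lemma~\ref{exclude}(c) gives $\dim X\geqslant\delta_i+15+3$. Otherwise $\dim X\geqslant\delta_i+8+6$, with equality only in the case stated.

In particular, the two pairs in $E_6$ could occur only with $G$ simple. Then $X$ would be spherical, so they do not occur.
\end{proof}

\begin{lemma}\label{free}
Under the assumptions of \ref{min}, one has $o(X)=\dim U\geqslant\dim H$.
\end{lemma}

\begin{proof}
Let $h^\vee$ denote the dual Coxeter number, and let $d_{ij}$ be the Dynkin index of $H^{(j)}$ in $G_i$. The trace form of $\mathfrak g/\mathfrak h$ on the Lie algebra of $H^{(j)}$ is the Killing form multiplied by
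\[
\ell_j=-1+\textstyle\sum_id_{ij}\,h^\vee(G_i)/h^\vee(H^{(j)}).
\]
Every non-zero term of the sum exceeds $1$, because $H_i\neq G_i$. So $\ell_j>1$ for shared components.

For an unshared component, the table shows that either $h^\vee(G_i)>2h^\vee(H^{(j)})$, or $d_{ij}\geqslant2$ and $h^\vee(G_i)>h^\vee(H^{(j)})$. The only possible exceptions are the larger component in $(3,5)$ or $(3,6)$, and the long root $\SL_2$ in $\SO_4\subset G_2$. These are in fact shared, by lemma~\ref{exclude}(b),(c) and because $X$ is not spherical. Thus $\ell_j>1$ for all $j$.

By the criterion of Andreev, Vinberg and Elashvili \cite{AVE}, it follows that the generic stabilizer $S$ of $H$ on $\mathfrak g/\mathfrak h$ is finite. Let $c$ be the codimension of a general Borel orbit in $X$, and $r$ the rank of $X$. Panyushev's formulas \cite{Pa} are
\[
2c+r=\dim G-2\dim H+\dim S,\qquad r=\operatorname{rank}G-\operatorname{rank}S .
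\]
They give $c=\dim U-\dim H$. So this number is non-negative, and a Borel subgroup of $G$ has finite generic stabilizer on $X$.
\end{proof}

\section{Homogeneous varieties of low dimension, continued}\label{ctd}

We first treat two families, with no bound on the dimension. We then reduce most of the table to them.

\begin{proposition}\label{three}
Let $V=V_1\perp V_2\perp V_3$ be a quadratic space of dimension $n$, and suppose that each $a_j=\dim V_j$ is at most $\nu=\lfloor n/2\rfloor$. Then $X=\SO(V)/\prod_j\SO(V_j)$ is rational.
\end{proposition}

\begin{proof}
Let $q$ be the form on $V$, and let $L$ be a general isotropic subspace of dimension $\nu$. Then $L_j=L\cap V_j^\perp$ has dimension $\nu-a_j$. It carries the non-degenerate form
\[
f_j=q\circ\mathrm{pr}_{j+1}=-q\circ\mathrm{pr}_{j+2},
\]
where indices are taken modulo $3$. The two non-zero projections of the $L_j$ to any one summand of $V$ are orthogonal to each other. If $n$ is even, they fill that summand, and $L=\bigoplus L_j$. If $n$ is odd, they leave an orthogonal line in each summand. Then $L=\bigoplus L_j\oplus\ell$, where $\ell$ is spanned by a sum $v_1+v_2+v_3$ of anisotropic vectors on these lines. The conditions of generality used here are open, and one satisfies them by building $L$ from graphs of anti-isometries.

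By Witt's theorem, these $L$ form a single orbit under $\prod\OO(V_j)$ if $n$ is even. If $n$ is odd, the orbit is determined by the ratios of the $q(v_j)$, whose sum is zero. Let $P$ be the stabilizer of $L$. It follows that $K=k(P\bs X)$ has transcendence degree $\leqslant1$, so it is rational by L\"uroth's theorem.

The generic $P$-orbit has a $K$-point, since $K$ has cohomological dimension $\leqslant1$ \cite[III.2.4]{Se}. The stabilizer $S\subset P_K$ of this point acts faithfully on $L_K$. It acts as a subgroup of finite index in $\prod\OO(f_j)$, times $\mu_2$ if $n$ is odd, where the $f_j$ are now forms over $K$. By lemma~\ref{Ros} for $R_u(P)$, it remains to show that $\GL_\nu/S$ is $K$-rational.

Diagonalize the $f_j$, and let $\Gamma$ be the diagonal subgroup of $S$. The twists of $S/\Gamma$ are products of varieties of frames, so $\Gamma$ is a rational reduction of $S$. Since $S$ lies in an orthogonal group of $L_K$, we have $o(\GL_\nu/S)=\binom\nu2\geqslant\dim S$. Now apply lemma~\ref{cancel} over $K$ to $\GL_\nu/\Gamma$.
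\end{proof}

\begin{setup}\label{classes}
Let $G=\prod G_i$ be simply connected, and assume that $R$ has trivial kernel on each $G_i$. Let $H=\SL_2^n/C\subseteq G$, where $C\subseteq\mu_2^n$. The \emph{class} of the $j$-th component is the $j$-th coordinate character of $C$. An $H$-torsor gives quaternion algebras $Q_1,\dots,Q_n$, and their Brauer classes satisfy every linear relation that holds among the classes of the components. We say that $G_i$ \emph{involves} a class if some component of that class maps non-trivially to $G_i$. Consider two situations.
\begin{itemize}
\item[(I)] The distinct non-zero classes are linearly independent, and each $G_i$ involves at most one of them.
\item[(II)] There are exactly three non-zero classes, their sum is zero, and each $G_i$ with $i\neq1$ involves at most one of them.
\end{itemize}
\end{setup}

\begin{proposition}\label{A1n}
In both situations, $H$ has a finite abelian rational reduction $\Gamma$ whose torsors become trivial in every $G_i$, except possibly in $G_1$ in situation \textup{(II)}.

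In situation \textup{(II)}, $\Gamma$ is generated by $n$ elements. It has characters $\alpha,\beta_1,\beta_2$ of order $2$ such that, with $\beta_3=\beta_1\beta_2$, it acts on all components of the $a$-th class through the same map $(\alpha,\beta_a):\Gamma\to\mu_2^2\subset\SO_3$.
\end{proposition}

\begin{proof}
Components of class zero are direct factors isomorphic to $\SL_2$. Deleting them is a rational reduction, so assume there are none.

\emph{Construction of $\Gamma$.} Let $J_a$ be the set of components of class $a$. Fix two anticommuting elements $x,y\in\SL_2$. Let $x_a,y_a,z_a$ be the diagonal copies of $x,y,-1$ in $\SL_2^{J_a}$. In situation (I), $C$ is generated by the $z_a$, and we let $\Gamma_0\subset H$ be generated by the $x_a$ and $y_a$. In situation (II), $C=\langle z_1z_3,z_2z_3\rangle$, and we put
\[
\Gamma_0=\langle\, y_1y_2y_3,\ x_1x_3,\ x_2x_3\,\rangle\subset H .
\]
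In both situations $\Gamma_0$ is abelian.

Let $I$ be the set of all indices $i$, with $1$ omitted in situation (II). Suppose that $i\in I$ and $G_i$ involves the class $a$. Then $z_a$ maps to the identity of $G_i$, so the diagonal $\SL_2\subseteq\SL_2^{J_a}$ maps to $G_i$ through $\SO_3$. Hence its Dynkin index $\sum_{j\in J_a}d_{ij}$ is even. Moreover, all $\Gamma_0$-torsors become trivial in $G_i$, by lemma~\ref{standard}.

Let $\Lambda\subseteq\bF_2^n$ be the span of the vectors $(d_{ij})_j$ for $i\in I$. Its annihilator $Z'\subseteq\mu_2^n$ contains every $z_a$. Put $\Gamma=\Gamma_0\cdot(Z'/C)$. Since $K$ contains all roots of unity, every $\Gamma$-torsor has the form $\lambda\cdot E_0$, with $E_0$ a $\Gamma_0$-torsor and $\lambda=(\lambda_j)\in H^1(K,Z')$. Write $Q_a$ for the common quaternion algebra of class $a$. For $i$ and $a$ as above, (R3) gives
\[
R_i(\lambda\cdot E_0)=\bigl(\textstyle\prod_j\lambda_j^{d_{ij}}\bigr)\cup[Q_a]=0 .
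\]
So the torsor becomes trivial in $G_i$.

In situation (II), the centre $Z(H)\cong\mu_2^{n-2}$ contains $(y_1y_2y_3)^2\neq1$. Thus $\Gamma_0Z(H)$ is generated by $n$ elements, and so is its subgroup $\Gamma$. We take $\alpha,\beta_1,\beta_2$ trivial on $Z(H)$ and dual to the three generators of $\Gamma_0$.

\emph{Reduction to $\Gamma$.} Choose a set $P$ of coordinates such that $\Lambda\to\bF_2^P$ is bijective, and put $N=\SL_2^P$. Then $\mu_2^n=\mu_2^P\times Z'$. The set $P$ contains no $J_a$, since the vectors of $\Lambda$ have even weight on $J_a$. It follows that $N\Gamma=N\rtimes\Gamma$, and that
\[
H/N\Gamma=\bigl(\textstyle\prod_{j\notin P}\PGL_2\bigr)/\Gamma_0 .
\]
By lemma~\ref{semidirect}, $\Gamma$ is a rational reduction of $N\Gamma$. It remains to see that every twist of $H/N\Gamma$ is rational.

Project to one factor $\PGL_2$ from each class. The fibres of the twisted projection are products of varieties of isomorphisms between isomorphic quaternion algebras, so they are rational. In situation (I), the base is a product of varieties of frames.

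In situation (II), the base parametrizes anticommuting pairs of invertible pure quaternions $u_a,v_a\in Q_a$, for $a=1,2,3$, subject to
\[
u_1^2=u_2^2=u_3^2,\qquad v_3^2=v_1^2v_2^2 .
\]
These are taken up to a common scaling of the $u_a$, and up to scalings of $(v_1,v_2,v_3)$ by $(s_1,s_2,s_1s_2)$. We choose them in turn. The point $[u_1:u_2]$ lies on the Albert quadric of $Q_1\otimes Q_2$. This quadric is isotropic, because $Q_1\otimes Q_2$ is Brauer equivalent to $Q_3$. Put $c=u_1^2$. Then $\sqrt c$ splits $Q_3$, so the quadric $u_3^2=c$ has a rational point. Next, $[v_1]$ and $[v_2]$ run over open parts of projective lines. Finally $v_3$ runs over a conic, which has a rational point because $Q_3\cong(c,v_1^2v_2^2)$. Every stage is rational.
\end{proof}

Call a component of a semisimple group $H\subseteq G$ \emph{split} if all its twists by admissible torsors are split. Call it \emph{quaternionic} if it has type $A_1$, $A_3$, $C_2$ or $C_3$ and, for all these twists, the Tits algebra of the natural module of $\SL_2$, $\SL_4$, $\Sp_4$ or $\Sp_6$ has index $\leqslant2$.

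\begin{lemma}\label{quat}
Suppose that every component of $H$ is split or quaternionic. In the universal cover of $H$, delete the split components of rank $\geqslant2$. Replace each remaining $\SL_4$ by the block diagonal $\SL_2^2$, and each remaining $\Sp_{2m}$ by $\SL_2^m$. Then the image $H^*\subseteq H$ of the resulting subgroup is a rational reduction of $H$.
\end{lemma}

\begin{proof}
A twist of $\Sp_{2m}/\SL_2^m$ parametrizes the orthogonal frames of a hermitian space over a quaternion algebra, so it is rational. For a split component, pass to a Borel subgroup. For $\SL_4$, pass to the parabolic subgroup of type $(2,2)$. The corresponding twisted flag varieties have rational points, so they are rational. Finally, pass to the derived group of a Levi subgroup. The fibres of this last step are built from torsors under split tori and unipotent groups.
\end{proof}

\begin{theorem}\label{ThDim}
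Let $H\subseteq G$ be connected linear algebraic groups. If $\dim(G/H)\leqslant53$, then $G/H$ is rational.
\end{theorem}

\begin{proof}
Suppose not, and take $(G,H)$ as in \ref{min}. By lemmas~\ref{abelian}(a) and~\ref{free}, we have a contradiction as soon as $H$ has a finite abelian rational reduction all of whose torsors are admissible. Call such a subgroup \emph{good}.

\medskip\noindent
\emph{Step 1: four cases treated directly.}

(i) Suppose $H$ is simple. By the table and \eqref{dim}, either $H$ is $\SO_3$, $\PGL_3$ or $\SO_5$, or else $G=\SL_n$ and $H$ is $\SO_n$, $G_2$ or $\Spin_7$. The standard subgroup is good, by lemmas~\ref{standard} and~\ref{dichotomy}, or because $G$ is special.

(ii) Suppose one of the pairs is an entry for $\Sp_{10}$, an entry $(a,\mathrm{ad})$, or $\SL_3\times\SO_3\subset F_4$. Then $G$ is simple, by prop.~\ref{table}. Here $H$ is the direct product of a special group with $\SO_3$, $\SO_5$ or $\PGL_3$. The standard subgroup of the latter is good.

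(iii) Suppose one of the pairs is $A_2^2$, $A_1^3$ or $\SO_3\times\SO_3$ in $F_4$. Again $G$ is simple; for $A_2^2$ this is because sharing an $A_2$ would give $\dim X\geqslant36+20+8$. The standard subgroup of $\SO_3\times\SO_3$ is good by lemma~\ref{dichotomy}.

The group $A_2^2=(\SL_3\times\SL_3)/\mu_3$ is $\SL_3\rtimes\PGL_3$. The group $A_1^3$ lies in $A_1C_3$ or in $A_1G_2$, and in either case it is $\SO_4\times\SO_3=\SL_2\rtimes(\SO_3\times\SO_3)$. In both semidirect products we can take the normal subgroup to be generated by long root subgroups, so that it has Dynkin index $1$. Lemma~\ref{semidirect} then reduces $H$ to the complement, whose standard subgroup is good.

(iv) Suppose $G$ is simple, with three full blocks, and no component acts on two blocks. Then $X$ is rational by prop.~\ref{three}.

From now on these four cases are excluded.

\medskip\noindent
\emph{Step 2: every component is split or quaternionic.}

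Since $H$ is not simple and the incidence graph is connected, every component occurs in some non-simple $H_l$. By \eqref{dim} and lemma~\ref{exclude}(c), the only simple $H_i$ still possible are $\SO_5\subset\SL_5$ and $\SO_6\subset\SL_6$.

Consider a component of rank $\geqslant2$ in a non-simple $H_l$. Suppose first that the entry is $(3,5)$, $(4,5)$, $(3,6)$, $(a,8')$, $A_1A_3$, $A_1C_2$ or $A_1C_3$. Then the tensor product of the natural module of this component with that of some $A_1$ is an $H_l$-module. It occurs in the spin module in the first three cases, and in the smallest module of $G_l$ in the others. So the component is quaternionic.

In $\SO_3\times G_2\subset F_4$, the component $G_2$ has Dynkin index $1$. It is split, by (R1), (R3) and lemma~\ref{standard}.

There remain $(3,3,5)$ and $(3,4,5)$. As (iv) is excluded, either one $A_1$ acts on both of the first two blocks, or $G=G_l\times G_2$ and the two components $A_1$ form $\SO_4\subset G_2$. In both cases the twists of the first two blocks have the same Clifford invariant. The twist of the third block then has trivial Clifford invariant, so the component $B_2$ is split.

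\medskip\noindent
\emph{Step 3: the classes of $H^*$.}

Lemma~\ref{quat} gives a rational reduction $H^*=\SL_2^n/C$. The group $C$ is the intersection of the kernels of the maps $\mu_2^n\to G_i$. So the relations among the classes are generated by those imposed by the individual $G_i$.

For every remaining entry other than $\Sp_8$ and those with three blocks, $\pi_1(H_i)$ has order $\leqslant2$. The relations imposed by such an entry say that some of its classes vanish and that the others coincide. For $\Sp_8$, the three classes have sum zero. For three blocks, the components acting on any one block have the same class, and the classes of the three blocks have sum zero. (A block on which $H^*$ acts trivially has class zero.) By \eqref{dim}, at most one factor is of these last two kinds. If there is one, call it $G_1$.

Suppose there is no such $G_1$, or that its three classes are not distinct and non-zero. Then all relations are generated by relations with at most two terms, and we are in situation (I). Prop.~\ref{A1n} provides a good subgroup, a contradiction.

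\medskip\noindent
\emph{Step 4: three distinct non-zero classes.}

Now no component acts on two blocks of $G_1$. Since (iv) is excluded, $G_1$ is $\Sp_8$, or has blocks $(3,3,3)$, $(3,3,4)$ or $(3,3,5')$. Every other factor has $\delta_l\leqslant23$. A component of rank $\geqslant2$ in such a factor would be shared, giving $\dim X\geqslant27+14+14+10$. Hence $H=H^*$.

Let $r_l$ be the number of components of $H_l$, and $u_l$ the number of positive roots of $G_l$. The possibilities are:
\begin{center}
\begin{tabular}{c||ccc|ccccc}
 & \multicolumn{3}{c|}{$l=1$, other than $\Sp_8$} & \multicolumn{5}{c}{$l\neq1$}\\
$G_l$ & $\Spin_9$ & $\Spin_{10}$ & $\Spin_{11}$ & $\SL_4$ & $G_2$ & $\Sp_6$ & $\Spin_7$ & $\Spin_8$\\ \hline
$r_l$ & 3 & 4 & 3 & 2 & 2 & 2 & $\leqslant3$ & $\leqslant4$\\
$u_l$ & 16 & 20 & 25 & 6 & 6 & 9 & 9 & 12
\end{tabular}
\end{center}
For $l\neq1$, all components of $H_l$ have the same class, except in $\Sp_6$, where one of the two has class zero. By \eqref{dim}, $\Sp_6$ occurs at most once. As the incidence graph is connected, there is no fourth non-zero class. So we are in situation (II). Take $\Gamma$ from prop.~\ref{A1n}. If $G_1=\Sp_8$, then $\Gamma$ is good.

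Otherwise, let $E$ be a $\Gamma$-torsor, and denote the square class $\chi(E)$ simply by $\chi$. Add $\langle1\rangle$ to the twist of each block of odd dimension. The three Witt classes become
\[
\pf{\alpha,\beta_1},\qquad\pf{\alpha,\beta_2},\qquad\langle\mu\rangle\pf{\alpha,\beta_1\beta_2},
\]
where $\mu$ is a character of $\Gamma$ of order $\leqslant2$, trivial unless the third block is $4$. Their sum is $\langle\beta_1\rangle\pf{\alpha,\beta_1\beta_2,\beta_1\mu}$. Thus $E$ is admissible exactly when this $3$-fold Pfister form is hyperbolic.

By connectedness, $n\leqslant r_1+\sum_{l\neq1}(r_l-1)$. The values above satisfy $4r_1+3\leqslant u_1$, and $4(r_l-1)\leqslant u_l$ for $l\neq1$. Therefore
\[
\dim H+n+3=4n+3\leqslant\textstyle\sum_lu_l=o(X).
\]
By lemma~\ref{abelian}(b), $X$ is rational. This contradiction completes the proof.
\end{proof}

This also supplies the low dimensional case of theorem~\ref{ThRank}.

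\section{Concluding remarks}

We first combine the two bounds.

\begin{corollary}\label{rank5}
Suppose that the quotient of $G$ by its radical has rank $\leqslant5$, or more generally has dimension $\leqslant62$. Then $G/H$ is rational for every connected closed subgroup $H$.
\end{corollary}

\begin{proof}
Semisimple groups of rank $\leqslant5$ have dimension $\leqslant55$. By \cite[Lemma~2.10]{CZ}, we may assume that $G$ is semisimple. If theorem~\ref{ThRank} does not apply, then $\dim H\geqslant9$, and theorem~\ref{ThDim} does.
\end{proof}

Some bound on the rank is needed in theorem~\ref{ThRank}. To see this we borrow a device of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}: force several symbols to coincide which cannot all ramify at the same valuation.

\begin{proposition}\label{six}
The group $H=\PGL_4\times\PGL_4$, of rank $6$, embeds in a product $G$ of two special orthogonal groups so that $G/H$ is not stably rational.
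\end{proposition}

\begin{proof}
Let $A$ be a central simple $K$-algebra of degree $4$. By \cite{RST}, its trace form has Witt class $q_2+q_4$. Here $q_2$ is the norm form of the quaternion algebra of class $2[A]$, and $q_4$ is a $4$-fold Pfister form, hyperbolic exactly when $A$ is cyclic. Thus the orthogonal $\PGL_4$-modules $\mathrm{End}(k^4)$ and $\mathrm{End}(\Lambda^2k^4)$ have twists of Witt classes $q_2+q_4$ and $q_2$.

An $H$-torsor is a pair $(A,A')$. Taking sums and tensor products of these modules, we obtain orthogonal $H$-modules $V$ and $V'$ whose twists have classes $q_4+q_2q_2'$ and $q_4'+q_2q_2'$. Let $G=\SO(V)\times\SO(V')$. Let $\sigma_0,\sigma,\sigma'\in H^4(K,\mathbb{Z}/2)$ be the symbols of $q_2q_2'$, $q_4$, $q_4'$. Over $K=k(G/H)$, the three symbols of the generic torsor are equal.

Their common value is unramified at every discrete valuation of $K/k$. Indeed, if the residues of $A$ and $A'$ both have order $\leqslant2$, then $2[A]$ and $2[A']$ are unramified, and so is $\sigma_0$. Suppose instead that the residue of $A$, say, has order $4$. By Witt's index formula, $A$ is split over the completion by the corresponding unramified cyclic extension of degree $4$. So $A$ becomes cyclic, and $\sigma$ vanishes over the completion.

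It remains to show that the common value is non-zero. By specialization, it suffices to find one admissible torsor with $\sigma_0\neq0$. For a versal pair $(A,A')$, the three symbols are linearly independent. One sees this by specializing to two generic cyclic algebras, and to a generic biquaternion algebra paired with a split one.

Now pass to the generic splitting tower of the twist of $V$, and then to that of $V'$. By \cite{OVV}, the function field of a form of dimension $>16$ kills nothing in $H^4(-,\mathbb{Z}/2)$, and that of a $4$-fold Pfister form kills only its symbol. Our two forms lie in $I^4$, so every step of their towers is of one of these kinds. The kernel on $H^4$ is therefore spanned by $\sigma+\sigma_0$ and $\sigma'+\sigma_0$, and $\sigma_0$ survives.

A stably rational field over $k$ has no non-zero unramified class of positive degree \cite{CTO}.
\end{proof}

In dimension $54$ the table acquires new entries, such as $(\SO_3)^4\subset\SO_{12}$. There four quaternion classes have sum zero, and prop.~\ref{A1n} no longer applies. We leave the following open.

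\begin{question}
What is the least dimension of a non-rational variety $G/H$ with $H$ connected? Is the least semisimple rank of such an $H$ equal to $3$, $4$, $5$ or $6$?
\end{question}

\end{document}
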